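# A proof of Kenyon's conjecture on spanning trees of planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar graph with $m$ edges has at most $e^{2\mathrm Cm/\pi}=(1.7916\ldots)^m$ spanning trees, where $\mathrm C$ is Catalan's constant. This is Kenyon's conjecture. It is equivalent to the conjecture of Champanerkar, Kofman and Purcell that $2\pi\log\det K\le v_{\rm oct}\,c(K)$ for every link $K$. We also show that the maximum number of spanning trees of a simple planar graph with $n$ vertices has growth rate exactly $5.0295\ldots$, the value for the triangular lattice. Both results follow from one sharp inequality for planar networks with arbitrary conductances.

## 1. Introduction

Graphs are finite and connected. They may have loops and parallel edges unless called simple. Let $\tau(G)$ be the number of spanning trees of $G$. We write $\mathrm C=0.91596\ldots$ for Catalan's constant. The volumes of the regular ideal hyperbolic octahedron and tetrahedron are $v_{\rm oct}=4\mathrm C$ and $v_{\rm tet}=1.01494\ldots$.

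### 1.1. Previous results

**Bounds in terms of edges.** Kenyon [K1, Problem 2] asked for the supremum of $\tau(G)^{1/m}$ over planar graphs with $m$ edges. Large square grids approach $e^{2\mathrm C/\pi}=1.7916\ldots$, and *Kenyon's conjecture* states that no planar graph does better [CKP, Conjecture 2.3]. It is equivalent to the *determinant density conjecture* $2\pi\log\det K\le v_{\rm oct}\,c(K)$, where $c(K)$ is the crossing number of the link $K$ [CKP, Conjecture 1.1].

To our knowledge, the best previous upper bound has base $1.8393\ldots$, the real root of $x^3=x^2+x+1$. It is due to Stoimenow [S]; see [CKP, §2]. Champanerkar and Kofman [CK] recently verified the periodic version of the conjecture for infinite families of lattices. They asked whether the square lattice is the only extremal one [CK, Question 6].

**Bounds in terms of vertices.** Let $T(n)$ be the maximum of $\tau(G)$ over simple planar graphs with $n$ vertices. Ribó Mor and Rote showed that its exponential growth rate lies between $5.0295\ldots$ and $16/3$ (see [R, BuS]). Buchin and Schulz [BuS] proved $T(n)=O(5.2852^n)$, which is quoted as the best known bound in [ChKP]. For 3-connected planar graphs whose faces all have degree at least $4$, or at least $5$, they obtained the bases $3.4162$ and $2.7157$.

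### 1.2. New results

For conductances $c_e>0$ put
$$
Z(G,c)=\sum_{T\text{ spanning tree}}\ \prod_{e\in T}c_e,
\qquad
\psi(c)=\frac2\pi\int_0^c\frac{\arctan t}{t}\,dt .
$$
Note that $\psi>0$ and $\psi(1)=2\mathrm C/\pi$.

**Theorem 1.** *For every planar graph $G$ and all positive conductances,*
$$
\log Z(G,c)\le\sum_{e\in E(G)}\psi(c_e).
$$

The right side is Kenyon's local formula for the free energy of an isoradial graph with its critical conductances [K2]. So the formula that is exact in the integrable case is an upper bound for every planar network.

The case $c\equiv1$ is Kenyon's conjecture. We prove it in a stronger form.

**Theorem 2.** *Let $G$ be a plane graph with $m\ge1$ edges, and let $N$ be the total number of its vertices and faces of degree different from $4$. Then $N>0$ and*
$$
\log\tau(G)\le\frac{2\mathrm C}{\pi}\,m-\frac N{1600}.
$$
*Consequently, $\det K<\exp\big(v_{\rm oct}\,c(K)/2\pi\big)$ for every nontrivial non-split link $K$.*

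It follows that the square lattice is the unique planar lattice of maximal spanning tree entropy per edge (§7).

**Theorem 3.** *Let $g\in\{3,4,5\}$. A plane graph with $n$ vertices whose faces all have degree at least $g$ has fewer than $\alpha_g^{\,n}$ spanning trees, where*
$$
\alpha_3=e^{5v_{\rm tet}/\pi}=5.0295\ldots,\qquad
\alpha_4=e^{4\mathrm C/\pi}=3.2099\ldots,\qquad
\alpha_5=2.575 .
$$
*The constants $\alpha_3$ and $\alpha_4$ are best possible. In particular, $\lim_{n\to\infty}T(n)^{1/n}=\alpha_3$.*

### 1.3. Method and related work

We use a *closed discrete 2-form* that depends on the diagonals of a quadrilateral. Closedness means that the action is determined by boundary data. For two functions $\eta$ and $\eta'$, the value of the form on a square is
$$
\mathcal L(\eta,\eta')=(\eta_{NW}-\eta_{SE})(\eta'_{NE}-\eta'_{SW})-(\eta_{NE}-\eta_{SW})(\eta'_{NW}-\eta'_{SE}). \tag{1}
$$
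When $\eta'$ is conjugate to $\eta$, the same expression is twice the Lagrangian of Bobenko and Suris [BoS, §4.1] for the discrete Dirichlet energy. We apply (1) to the height functions of two spanning trees. The proof has three steps.

1. We encode spanning trees as perfect matchings in $\mathbb Z^2$ and write $Z^k$ as a sum over monotone chains of $k$ matchings. There are only polynomially many chains. To leading order, the matchings in a chain interact through a signed loop count and the kernel of the Hilbert transform (§§2–3).
2. Closedness of (1) turns the loop count into a sum with one term for each edge of $G$ (§4).
3. A sharp inequality for conjugate functions bounds the contribution of each edge separately (§5).

The star-triangle map then gives the correction term in Theorem 2.

The weights in step 1 are modelled on the face weights of solvable lattice models [JMO]. The cancellation of poles follows the idea of the Kempe-move argument of Robert and Wagner [RW]. Step 3 uses the classical method of harmonic majorants for conjugate functions; compare [P, D]. We prove all three steps in full.

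Two standard combinatorial results are quoted in §6: Temperley's bijection, and the fact that planar graphs are minors of grids.

## 2. Loops and heights

Call a point of $\mathbb Z^2$ *white* if its coordinate sum is odd, and *black* otherwise. In §§2–4, a *face* means a unit square of the lattice $\mathbb Z^2$.

Let $\Gamma$ be a finite subgraph of $\mathbb Z^2$, not necessarily connected, with positive edge weights. Assume that its set $\mathcal M$ of perfect matchings is nonempty. Let $w(M)$ be the product of the weights of the edges of $M$, and put $Z=\sum_{M\in\mathcal M}w(M)$. For a vertex $p$, let $M(p)\in\{\rightarrow,\uparrow,\leftarrow,\downarrow\}$ be the direction from $p$ to its partner in $M$.

Regard a matching as a 1-chain with its edges oriented from white to black. Then $M'-M$ is a sum of vertex-disjoint oriented simple cycles, the *loops* of $(M,M')$. Put $\operatorname{sgn}\gamma=1$ for a counterclockwise loop and $\operatorname{sgn}\gamma=-1$ for a clockwise loop. The *signed loop count* is
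$$
\Omega(M,M')=\sum_\gamma\operatorname{sgn}\gamma .
$$

Fix $M_0\in\mathcal M$. The *height* $h_M(f)\in\mathbb Z$ is the winding number of $M-M_0$ about the face $f$. The function $h_M$ vanishes far from $\Gamma$ and determines $M$. We write $M\le M'$ if $h_M\le h_{M'}$ on all faces.

The difference
$$
d=h_{M'}-h_M=\sum_\gamma(\operatorname{sgn}\gamma)\,\mathbf 1_{\text{inside }\gamma}
$$
is constant on each region of the complement of the loops. It changes by at most $1$ between adjacent faces. Let $d_{\rm in}(\gamma)$ and $d_{\rm out}(\gamma)$ be its values just inside and just outside $\gamma$, so that $d_{\rm in}-d_{\rm out}=\operatorname{sgn}\gamma$. Define a rational function of $x$ by
$$
W_x(M,M')=\prod_\gamma\frac{x+d_{\rm in}(\gamma)}{x+d_{\rm out}(\gamma)} .
$$

This product has a local expression. Let $p^+$ be the face whose lower left corner is $p$. For two directions $D,D'$ put
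$$
\nu(D,D')=\begin{cases}
1&\text{if }\{D,D'\}=\{\uparrow,\rightarrow\},\\
-1&\text{if }\{D,D'\}=\{\downarrow,\leftarrow\},\\
0&\text{otherwise.}
\end{cases}
$$

**Lemma 4.** *We have*
$$
W_x(M,M')=\prod_{p\in V(\Gamma)}\big(x+d(p^+)\big)^{\nu(M(p),M'(p))},
$$
*and the exponents sum to zero.*

*Proof.* Only vertices on loops contribute. Traverse a loop counterclockwise, regardless of its sign, so that its inside is on the left. The vertices with nonzero exponent are the following turns.

| Change of heading | Exponent | Position of $p^+$ |
|---|---|---|
| south to east | $+1$ | inside |
| east to south | $-1$ | inside |
| west to north | $+1$ | outside |
| north to west | $-1$ | outside |

The heading makes one full counterclockwise revolution. So the first kind of turn occurs once more than the second, and the fourth occurs once more than the third. The total exponent of $x+d_{\rm in}$ is therefore $1$, and that of $x+d_{\rm out}$ is $-1$. ∎

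## 3. Powers of the partition function as sums over chains

Let $\mathbf M=(M_1,\dots,M_k)\in\mathcal M^k$, and let $\lambda=(\lambda_1,\dots,\lambda_k)$ be variables. Put $h_a=h_{M_a}$ and $H_a=\lambda_a+h_a$. Define
$$
A(\mathbf M;\lambda)=\prod_a w(M_a)\prod_{a<b}W_{\lambda_b-\lambda_a}(M_a,M_b).
$$
By Lemma 4,
$$
A(\mathbf M;\lambda)=\prod_a w(M_a)\ \prod_{p}\ \prod_{a<b}\big(H_b(p^+)-H_a(p^+)\big)^{\nu(M_a(p),M_b(p))}. \tag{2}
$$
All zeros and poles of $A$ lie on the hyperplanes
$$
P_{i,j,r}=\{\lambda_j-\lambda_i+r=0\},\qquad i<j,\quad r\in\mathbb Z .
$$

### 3.1. Cancellation of poles

Fix $(i,j,r)$ and write $P=P_{i,j,r}$. Put $\varepsilon=\lambda_j-\lambda_i+r$ and $s=h_j-h_i-r$. Then
$$
W_{\lambda_j-\lambda_i}(M_i,M_j)=\prod_\gamma\frac{\varepsilon+s_{\rm in}(\gamma)}{\varepsilon+s_{\rm out}(\gamma)} . \tag{3}
$$
Call a loop $\gamma$ of $(M_i,M_j)$ *free* if $s_{\rm out}(\gamma)=0$ and $s$ vanishes nowhere inside $\gamma$. No free loop lies inside another.

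The *switch* at a free loop $\gamma$ exchanges the edges of $M_i$ and $M_j$ that lie on or inside $\gamma$. It produces two perfect matchings and preserves both $w(M_i)w(M_j)$ and $h_i+h_j$. It reverses $\gamma$ and every loop inside $\gamma$, so it replaces $s$ by $-s$ inside $\gamma$. Thus, inside $\gamma$, it replaces $(h_i,h_j)$ by $(h_j-r,\,h_i+r)$. In particular:
$$
\text{for }\lambda\in P\text{, the switch exchanges }H_i\text{ and }H_j\text{ inside }\gamma\text{ and changes no other height.} \tag{4}
$$
Switches preserve the set of free loops, taken without orientation. They are commuting involutions. A tuple with $q$ free loops therefore has an orbit of size $2^q$.

**Lemma 5.** *Let $\mathcal F\subseteq\mathcal M^k$ be closed under the switches for $(i,j,r)$, and put $S_{\mathcal F}(\lambda)=\sum_{\mathbf M\in\mathcal F}A(\mathbf M;\lambda)$.*

*(a) $S_{\mathcal F}$ has no pole along $P$.*

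*(b) Suppose that $r\neq0$ and that, for every tuple in $\mathcal F$, the function $s$ vanishes on some face. Then $S_{\mathcal F}$ vanishes along $P$.*

*Proof.* It suffices to treat the orbit of one tuple $\mathbf M$. Let $q$ be its number of free loops.

*Step 1: the order of one term.* Let $n_{\rm in}$ and $n_{\rm out}$ count the loops of $(M_i,M_j)$ with $s_{\rm in}=0$ and with $s_{\rm out}=0$. By (3), $A(\mathbf M;\cdot)$ has order $n_{\rm in}-n_{\rm out}$ along $P$.

Let $\gamma$ be a loop with $s_{\rm out}=0$ that is not free. Since $s_{\rm in}(\gamma)=\pm1$, some loop strictly inside $\gamma$ has $s_{\rm in}=0$. Choose an outermost such loop $\gamma'$. Then $\gamma$ is the innermost loop that surrounds $\gamma'$ and has $s_{\rm out}=0$. Hence $\gamma\mapsto\gamma'$ is injective, and
$$
n_{\rm in}-n_{\rm out}\ge-q .
$$

In case (b), $s=-r\ne0$ on the unbounded region, so there is a loop with $s_{\rm in}=0$. An outermost such loop is not surrounded by any loop with $s_{\rm out}=0$. It is therefore not in the image of the injection, and
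$$
n_{\rm in}-n_{\rm out}\ge1-q .
$$

*Step 2: the orbit sum factorizes.* The switch $\sigma_\gamma$ at $\gamma$ changes only those factors of (2) for which $p$ is on or inside $\gamma$. These vertex sets are disjoint for different free loops. So the orbit sum equals
$$
A(\mathbf M;\lambda)\prod_{\gamma\text{ free}}\big(1+\rho_\gamma(\lambda)\big),
\qquad
\rho_\gamma=\frac{A(\sigma_\gamma\mathbf M;\lambda)}{A(\mathbf M;\lambda)} .
$$
By Step 1, it remains to show that $\rho_\gamma$ is regular and equal to $-1$ at generic points of $P$.

*Step 3: the value of $\rho_\gamma$.* In (3), the factor of $\gamma$ changes from $(\varepsilon+s_{\rm in})/\varepsilon$ to $(\varepsilon-s_{\rm in})/\varepsilon$. The ratio is $-1$ at $\varepsilon=0$. For a loop strictly inside $\gamma$, both $s_{\rm in}$ and $s_{\rm out}$ are nonzero and change sign, so the ratio is $1$ at $\varepsilon=0$.

Now let $l\ne i,j$. The two $W$-factors that involve $l$ and one of $i,j$ have product
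$$
\prod_p\big(H_l(p^+)-H_i(p^+)\big)^{\nu(M_l(p),M_i(p))}\big(H_l(p^+)-H_j(p^+)\big)^{\nu(M_l(p),M_j(p))}. \tag{5}
$$
The order of the indices does not affect the sign, because the exponents in Lemma 4 sum to zero.

Take $\lambda\in P$, and let $p$ be on or inside $\gamma$. The switch exchanges $M_i(p)$ and $M_j(p)$. It also exchanges $H_i(p^+)$ and $H_j(p^+)$. If $p^+$ is inside $\gamma$, this is (4). Otherwise $p^+$ lies in the region just outside $\gamma$, where $s=0$ and the two values are equal. Hence (5) is unchanged, and $\rho_\gamma=-1$ on $P$. ∎

### 3.2. The chain formula

**Proposition 6.** *For every $k\ge1$,*
$$
Z^k=\sum_{M_1\le\dots\le M_k}\ \prod_a w(M_a)\prod_{a<b}W_{b-a}(M_a,M_b). \tag{6}
$$
*Every term is finite and positive.*

For a single 4-cycle, (6) is the binomial theorem.

*Proof.* By Lemma 5(a), the full sum $S=S_{\mathcal M^k}$ has no poles, so it is a polynomial in $\lambda$. If $\lambda$ has distinct coordinates, then $S(t\lambda)\to Z^k$ as $t\to\infty$, because each $W$-factor tends to $1$. Therefore
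$$
S\equiv Z^k .
$$

We evaluate $S$ at $\lambda^\circ=(1,2,\dots,k)$. Individual terms can be singular there, so we first group them. Put two tuples in the same *block* if, at every face $f$, they have the same multiset
$$
\{\,a+h_a(f):1\le a\le k\,\}.
$$
The hyperplanes $P_{i,j,r}$ through $\lambda^\circ$ are those with $r=i-j$. By (4), each block $\mathcal B$ is closed under the corresponding switches. By Lemma 5(a), $S_{\mathcal B}$ is regular at $\lambda^\circ$.

Say that $\mathcal B$ has a *tie* at $f$ if its multiset at $f$ has a repeated element. The strict inequalities
$$
1+h_1(f)<2+h_2(f)<\dots<k+h_k(f) \tag{7}
$$
hold far from $\Gamma$. If they hold at one face, then the weak inequalities hold at each adjacent face, since $h_b-h_a$ changes by at most $1$.

Suppose that $\mathcal B$ has a tie. Follow a path of adjacent faces from far away to a tie, and let $f$ be the first face on it with a tie. Every tuple in $\mathcal B$ satisfies (7) at the earlier faces of the path, and hence the weak form of (7) at $f$. So $a+h_a(f)$ is the $a$-th smallest element of the multiset at $f$. There is consequently an index $a$, the same for all tuples in $\mathcal B$, with
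$$
h_{a+1}(f)-h_a(f)=-1 .
$$
By Lemma 5(b), $S_{\mathcal B}$ vanishes along $P_{a,a+1,-1}$. This hyperplane contains $\lambda^\circ$, so $S_{\mathcal B}(\lambda^\circ)=0$.

The tuples in the remaining blocks are exactly those that satisfy (7) at every face. Since heights are integers, these are the chains $M_1\le\dots\le M_k$. For a chain, every numerator and denominator in $W_{b-a}(M_a,M_b)$ is at least $1$. Evaluating at $\lambda^\circ$ gives (6). ∎

### 3.3. A variational formula

For $n\in\mathbb Z$ put
$$
\kappa(n)=\int_0^1\log\left|\frac{n+1-y}{n-y}\right|dy
=(n+1)\log|n+1|-2n\log|n|+(n-1)\log|n-1|,
$$
with $0\log0=0$. The function $\kappa$ is odd, and $\kappa(n)=1/n+O(n^{-3})$ for $n\ge1$.

**Corollary 7.** *For fixed $\Gamma$ and fixed weights, as $k\to\infty$,*
$$
k\log Z=\max_{M_1\le\dots\le M_k}\Big[\sum_a\log w(M_a)+\sum_{a<b}\kappa(b-a)\,\Omega(M_a,M_b)\Big]+O(\log k). \tag{8}
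$$

*Proof.* A chain is determined by the number of times each matching occurs in it. So (6) has at most $(k+1)^{|\mathcal M|}$ terms, and $k\log Z$ is within $O(\log k)$ of the logarithm of the largest one.

For $M\le M'$ and $n\ge1$,
$$
\log W_n(M,M')=\sum_\gamma\log\Big(1+\frac{\operatorname{sgn}\gamma}{n+d_{\rm out}(\gamma)}\Big)=\kappa(n)\,\Omega(M,M')+O(n^{-2}).
$$
The implied constant depends only on $\Gamma$, and the error is zero when $M=M'$.

A chain changes value fewer than $|\mathcal M|$ times. So at most $|\mathcal M|\,n$ pairs with $b-a=n$ have $M_a\ne M_b$. The total error is $O\big(\sum_{n<k}n\cdot n^{-2}\big)=O(\log k)$, uniformly over chains. ∎

## 4. The closed 2-form

For $p\in V(\Gamma)$, the *cell* of $p$ is the closed unit square centred at $p$. Its corners are centres of faces, and we identify them with those faces. In this section we assume that **the union $\mathcal D$ of the cells is a closed topological disc**.

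Encode the direction $M(p)$ by two signs $(u_p(M),v_p(M))$:
$$
\rightarrow\ \mapsto(1,1),\qquad
\uparrow\ \mapsto(1,-1),\qquad
\leftarrow\ \mapsto(-1,-1),\qquad
\downarrow\ \mapsto(-1,1).
$$
Thus $u_pv_p=1$ for a horizontal edge and $u_pv_p=-1$ for a vertical edge.

**Lemma 8.** *For all $M,M'\in\mathcal M$,*
$$
\Omega(M,M')=\frac14\sum_{p\text{ white}}\big(u_p(M)\,v_p(M')-v_p(M)\,u_p(M')\big).
$$

*Proof.* We use Thurston's height function [T]. Each side of a cell crosses one edge $e$ of $\mathbb Z^2$. Orient $e$ from white to black, and require
$$
\eta_M(\text{face left of }e)-\eta_M(\text{face right of }e)=\mathbf 1_{e\in M}-\tfrac14 . \tag{9}
$$
These increments sum to zero around each cell. Since $\mathcal D$ is a disc, (9) has a solution $\eta_{M_0}$ on the corners of the cells. Then $\eta_M=\eta_{M_0}+h_M$ solves (9) for each $M$. The boundary of $\mathcal D$ lies in the unbounded component of the complement of $\Gamma$, so $h_M=0$ there. Hence all the functions $\eta_M$ have the same boundary values.

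On the cell of a white vertex $p$, (9) gives
$$
\eta_{NW}-\eta_{SE}=\tfrac12u_p,\qquad \eta_{NE}-\eta_{SW}=\tfrac12v_p .
$$
At a black vertex both signs are reversed. Put $\eta=\eta_M$ and $\eta'=\eta_{M'}$. For $p$ of either colour, the value of the form (1) on the cell of $p$ is therefore
$$
\mathcal L_p=\tfrac14\big(u_p(M)\,v_p(M')-v_p(M)\,u_p(M')\big).
$$

*Closedness.* Expanding (1) shows that $\mathcal L_p$ is the sum of $\eta(f)\eta'(f')-\eta(f')\eta'(f)$ over the four sides $f\to f'$ of the cell, taken clockwise. When we sum over cells, the interior sides cancel. The boundary sides contribute zero, because $\eta=\eta'$ on the boundary. Thus
$$
\sum_{p\text{ white}}\mathcal L_p+\sum_{p\text{ black}}\mathcal L_p=0. \tag{10}
$$

*Turning angles.* A loop of $(M,M')$ enters a white vertex along $M$ and leaves along $M'$. There $\mathcal L_p$ equals $\frac12$, $0$ or $-\frac12$ according as the loop turns left, goes straight or turns right. So its turning angle is $\pi\mathcal L_p$. At a black vertex the roles of $M$ and $M'$ are exchanged, and the turning angle is $-\pi\mathcal L_p$. At a vertex on no loop, $\mathcal L_p=0$. Each loop turns through $2\pi\operatorname{sgn}\gamma$ in total, so
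$$
\sum_{p\text{ white}}\mathcal L_p-\sum_{p\text{ black}}\mathcal L_p=2\,\Omega(M,M'). \tag{11}
$$
Adding (10) and (11) proves the lemma. ∎

## 5. An inequality for conjugate functions

Define the even function
$$
\mu(t)=\frac12\int_{\mathbb R}\frac{|y+t|}{\pi\cosh y}\,dy .
$$
It satisfies
$$
\mu(t)+\frac t2=\int_{\mathbb R}\frac{\max(y+t,0)}{\pi\cosh y}\,dy=\psi(e^t). \tag{12}
$$
Indeed, the last two expressions both tend to $0$ as $t\to-\infty$, and both have derivative $\frac2\pi\arctan e^t$.

**Lemma 9.** *For all $u,v\in\{\pm1\}^k$ and $t\in\mathbb R$,*
$$
\frac14\sum_{a<b}\kappa(b-a)(u_av_b-v_au_b)+\frac t2\sum_a u_av_a\le k\,\mu(t). \tag{13}
$$

*Proof.* Regard $u$ and $v$ as step functions, equal to $u_a$ and $v_a$ on $(a-1,a)$ and to $0$ outside $[0,k]$. The function
$$
\Phi(z)=\frac12\int_0^k\frac{v(y)}{y-z}\,dy
$$
maps the upper half-plane holomorphically into the strip $\Sigma=\{|\operatorname{Im}\zeta|<\pi/2\}$. It extends continuously to $\mathbb R\setminus\mathbb Z$, with
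$$
\operatorname{Im}\Phi(x)=\frac\pi2v(x),\qquad
\operatorname{Re}\Phi(x)=\frac12\sum_b v_b\log\left|\frac{b-x}{b-1-x}\right| .
$$
In particular,
$$
\int_{a-1}^a\operatorname{Re}\Phi(x)\,dx=\frac12\sum_b\kappa(b-a)\,v_b .
$$
Put $\ell(\zeta)=\frac12\operatorname{Re}\zeta+\frac t\pi\operatorname{Im}\zeta$. Since $\kappa$ is odd, the left side of (13) equals $\int_0^k u(x)\,\ell(\Phi(x))\,dx$. It therefore suffices to prove
$$
\int_0^k|\ell(\Phi(x))|\,dx\le k\,\mu(t). \tag{14}
$$

Let $U$ be the Poisson integral in $\Sigma$ of the boundary function $|\ell|$. It is harmonic in $\Sigma$, continuous on $\overline\Sigma$, and of at most linear growth. It satisfies $U(-\zeta)=U(\zeta)$.

Seen from $0$, harmonic measure has density $1/(2\pi\cosh y)$ at each of the points $y\pm i\pi/2$. For real $x$, the triangle inequality therefore gives
$$
U(x)=\frac14\int_{\mathbb R}\frac{|y+t+x|+|y+t-x|}{\pi\cosh y}\,dy\ \ge\ \mu(t)=U(0). \tag{15}
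$$

Consider the harmonic function $F=U\circ\Phi-\mu(t)$ on the upper half-plane. We have $\Phi(z)=O(|z|^{-1})$ at infinity, and $\nabla U(0)=0$ because $U$ is even. Hence $F(z)=O(|z|^{-2})$.

For $\delta>0$, the function $F$ is bounded on $\{\operatorname{Im}z\ge\delta\}$, so the Poisson formula gives
$$
\pi y\,F(i\delta+iy)=\int_{\mathbb R}\frac{y^2}{x^2+y^2}\,F(x+i\delta)\,dx .
$$
Letting $y\to\infty$ yields $\int_{\mathbb R}F(x+i\delta)\,dx=0$.

Uniformly in $0<\delta\le1$, the quantity $|F(x+i\delta)|$ is $O(x^{-2})$ for large $|x|$, and is $O\big(1+\sum_{a=0}^k\big|\log|x-a|\big|\big)$ for bounded $x$. By dominated convergence,
$$
\int_{\mathbb R}F(x)\,dx=0 .
$$

Outside $[0,k]$ the value $\Phi(x)$ is real, so $F(x)\ge0$ there by (15). Hence $\int_0^kF\le0$. For almost every $x\in[0,k]$ we have $\Phi(x)\in\partial\Sigma$, so $F(x)=|\ell(\Phi(x))|-\mu(t)$. This proves (14). ∎

## 6. Proof of Theorem 1

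Let $B$ be the square grid graph on $\{0,2,\dots,2L\}^2$, with edges of length $2$. Put
$$
R=\{0,1,\dots,2L\}^2\setminus\{(0,0)\}.
$$
The white points of $R$ are exactly the midpoints of the edges of $B$. The cells of the points of $R$ form a closed disc. We use two standard facts.

* **Grid minors** (see [RST]). Every planar graph is a minor of $B$ for large $L$. Parallel edges are handled by subdividing them first.
* **Temperley's bijection** (see [KPW]). Perfect matchings of the subgraph of $\mathbb Z^2$ induced on $R$ correspond bijectively to spanning trees of $B$. An edge of $B$ belongs to the tree exactly when its midpoint is matched to one of its endpoints.

**Reduction to matchings.** Since $\psi>0$, we may assume that $G$ has no loop edges. Represent $G$ as a minor of $B$. Its vertices become disjoint connected vertex sets of $B$, and its edges become distinct edges of $B$ joining these sets. Since $B$ is connected, we may enlarge the sets until they partition $V(B)$.

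Choose a spanning tree in each set, and let $E_0$ be the union of their edge sets. Then $T\mapsto E_0\cup T$ is a bijection from the spanning trees of $G$ to the spanning trees $T'$ of $B$ with
$$
E_0\subseteq T'\subseteq E_0\cup E(G).
$$

Define $\Gamma$ from the subgraph of $\mathbb Z^2$ induced on $R$ as follows.

* For $e\in E_0$, delete the unit edges perpendicular to $e$ at its midpoint.
* For $e\in E(B)\setminus(E_0\cup E(G))$, delete the halves of $e$.
* For $e\in E(G)$, give the halves of $e$ weight $c_e$.

All other edges have weight $1$. By Temperley's bijection, the partition function of $\Gamma$ is $Z=Z(G,c)$. The vertex set of $\Gamma$ is still $R$, so Lemma 8 applies.

**Only the edges of $G$ contribute.** Let $p$ be a white vertex that is not the midpoint of an edge of $G$. The edges of $\Gamma$ at $p$ are all horizontal or all vertical. So either $v_p=u_p$ for all matchings, or $v_p=-u_p$ for all matchings. In both cases $p$ contributes zero in Lemma 8.

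Fix a chain $M_1\le\dots\le M_k$. For $e\in E(G)$ with midpoint $p$, put $u^e_a=u_p(M_a)$ and $v^e_a=v_p(M_a)$. Let $\epsilon_e=1$ if $e$ is horizontal and $\epsilon_e=-1$ if it is vertical. Then
$$
\log w(M_a)=\sum_{e\in E(G)}\frac{1+\epsilon_e u_a^ev_a^e}{2}\,\log c_e .
$$
By Lemma 8, the expression in brackets in (8) equals
$$
\sum_{e\in E(G)}\Big[\frac k2\log c_e+\frac{\epsilon_e\log c_e}{2}\sum_a u^e_av^e_a+\frac14\sum_{a<b}\kappa(b-a)\big(u^e_av^e_b-v^e_au^e_b\big)\Big].
$$

**Conclusion.** Apply Lemma 9 with $t=\epsilon_e\log c_e$. Since $\mu$ is even, (12) shows that the term of $e$ is at most
$$
k\Big(\tfrac12\log c_e+\mu(\log c_e)\Big)=k\,\psi(c_e).
$$
Corollary 7 now gives
$$
k\log Z(G,c)\le k\sum_{e\in E(G)}\psi(c_e)+O(\log k).
$$
Divide by $k$ and let $k\to\infty$. ∎

## 7. Consequences

### Proof of Theorem 2

Let $N_-$ and $N_+$ count the vertices and faces of degree at most $3$ and at least $5$, respectively. Euler's formula gives
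$$
8=\sum_{\text{vertices}}(4-\deg)+\sum_{\text{faces}}(4-\deg)\le3N_--N_+ .
$$
Hence $N_->0$ and $N\le4N_-$.

Planar duality preserves $\tau$, $m$ and $N$. So we may assume that at least $N/8$ vertices have degree at most $3$. If $G$ has only one vertex, then $\tau(G)=1$ and $N\le m+2$, and the claim is clear. Otherwise, greedily choose a set $I$ of at least $N/32$ pairwise nonadjacent vertices of degree at most $3$.

Give all edges conductance $1$. A vertex of $I$ has $d\in\{1,2,3\}$ edges that are not loops. Delete the vertex, and join each pair of the $d$ other endpoints by an edge of conductance $1/d$. For $d=3$ this is the star-triangle map. The graph stays connected and planar, and the other vertices of $I$ are unaffected.

Taking a Schur complement in the matrix-tree theorem shows that this move divides $Z$ by $d$. Perform the move at every vertex of $I$ and then apply Theorem 1. Each move lowers the bound $m\psi(1)$ by at least
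$$
\delta_d=d\,\psi(1)-\log d-\binom d2\psi(1/d).
$$
Since $\psi(x)\le\frac2\pi\big(x-\frac{x^3}9+\frac{x^5}{25}\big)$ for $0<x\le1$, we get
$$
\delta_1>0.58,\qquad\delta_2>0.16,\qquad\delta_3>0.02 .
$$
Therefore $\log\tau(G)\le m\psi(1)-0.02\,N/32$, which is the stated inequality.

A minimal diagram of a nontrivial non-split link $K$ is connected, and its Tait graph $G$ has $c(K)\ge1$ edges. The determinant of $K$ is the absolute value of a signed count of the spanning trees of $G$ (see [CKP, §2]). Thus $\det K\le\tau(G)$, and the last claim follows from $v_{\rm oct}=4\mathrm C$. ∎

### Periodic lattices

Consider a biperiodic plane graph with bounded faces. Suppose that each fundamental domain contains $n_0$ vertices, $m_0$ edges, and $N_0$ vertices and faces of degree different from $4$. Let $z$ be its spanning tree entropy per vertex. Applying Theorem 2 to large square blocks of fundamental domains gives
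$$
n_0\,z\le\frac{2\mathrm C}\pi\,m_0-\frac{N_0}{1600}.
$$
This proves the upper bound in [CK, Conjecture 1]. That bound can be attained only if all vertices and faces have degree $4$, that is, only by the square lattice. This answers the second part of [CK, Question 6].

### Proof of Theorem 3

Euler's formula gives $m\le\frac g{g-2}(n-2)$. Apply Theorem 1 with all conductances equal to $c$. Since $Z(G,c)=c^{n-1}\tau(G)$,
$$
\log\tau(G)\le\frac{g(n-2)}{g-2}\,\psi(c)-(n-1)\log c<n\Big(\frac g{g-2}\,\psi(c)-\log c\Big).
$$
The last step uses $\psi(c)>0$ and $\psi(c)\ge\log c$, which follow from (12).

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin x|\,dx$ be the Lobachevsky function. Differentiation verifies that
$$
\psi(\tan\theta)=\frac2\pi\Big(\theta\log\tan\theta+\Lambda(\theta)+\Lambda\big(\tfrac\pi2-\theta\big)\Big).
$$
Choose $c=\cot(\pi/g)$. The logarithmic terms cancel, leaving
$$
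\frac{\log\tau(G)}n<\frac{2g}{\pi(g-2)}\Big(\Lambda\big(\tfrac\pi g\big)+\Lambda\big(\tfrac\pi2-\tfrac\pi g\big)\Big).
$$
We have $v_{\rm tet}=3\Lambda(\pi/3)=2\Lambda(\pi/6)$ and $\mathrm C=2\Lambda(\pi/4)$. So the right side equals $5v_{\rm tet}/\pi$ for $g=3$ and $4\mathrm C/\pi$ for $g=4$. For $g=5$ it equals $0.9454\ldots<\log2.575$.

The numbers $5v_{\rm tet}/\pi$ and $4\mathrm C/\pi$ are the limits of $n^{-1}\log\tau$ along large pieces of the triangular and square lattices (see [SW; CK, §1]). Hence $\alpha_3$ and $\alpha_4$ are best possible.

Finally, every face of a simple plane graph with $n\ge3$ vertices has degree at least $3$. Also, $T(n)$ is nondecreasing, since adding a pendant vertex preserves $\tau$. It follows that $T(n)^{1/n}\to\alpha_3$. ∎
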